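# The functional equation of Asai L-functions twisted by GL(2)

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

### 1.1 The functional equation for general automorphic L-functions

Let $F$ be a number field, and let $\mathbf G$ be a product of Weil restrictions to $F$ of general linear groups. Let $\Pi$ be a cuspidal representation of $\mathbf G(\mathbb A)$, and $r$ a representation of $^L\mathbf G$. The local Langlands correspondence supplies Artin factors at every place, and hence a complete Euler product $\Lambda(s,\Pi,r)$ and a global factor $\epsilon(s,\Pi,r)$. Langlands conjectured that:

1. $\Lambda(s,\Pi,r)$ is meromorphic on $\mathbb C$, and $\Lambda(s,\Pi,r)=\epsilon(s,\Pi,r)\Lambda(1-s,\Pi^\vee,r)$.
2. $\Lambda(s,\Pi,r)$ is the standard L-function of an automorphic representation of a general linear group.

For the Asai representation of $\operatorname{Res}_{E/F}\mathrm{GL}_n$, part 1 is known. The continuation and a functional equation are due to Flicker [Fl] and Shahidi [Sh]. Shankman [Sn] and Beuzart-Plessis [Be1] identified the local constants with Artin's.

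Part 2 is open for $n\ge 3$. To approach it through converse theorems, one needs part 1 for the twists of the Asai L-function by cusp forms on $\mathrm{GL}_m$. Already for $m=2$, the Langlands–Shahidi method requires the Dynkin diagram $T_{2,n,n}$, which is of finite type only when $n\le3$. We prove part 1 for $m=2$ and every $n$, for the representations described below.

### 1.2 The twisted Asai representation

Let $E/F$ be a quadratic extension of totally real fields. Let $\sigma$ be a unitary cuspidal representation of $\mathrm{GL}_n(\mathbb A_E)$, and $\pi$ one of $\mathrm{GL}_2(\mathbb A)$.

For a place $v$ of $F$, let $r_v$ be the Langlands parameter of $\pi_v$, and $\rho_v$ the Asai parameter of $\sigma$. Thus $\rho_v$ is the tensor induction of the parameter of $\sigma_v$ if $v$ does not split, and the tensor product of the two parameters above $v$ if it does. Let $L_v,\epsilon_v,\gamma_v$ be the Artin factors of the $2n^2$-dimensional representation $\rho_v\otimes r_v$, relative to a nontrivial character $\psi$ of $\mathbb A/F$. Put
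$$\Lambda(s)=\prod_vL_v(s),\qquad L_\infty(s)=\prod_{v\mid\infty}L_v(s),\qquad L^S(s)=\prod_{v\notin S}L_v(s),\qquad \epsilon(s)=\prod_v\epsilon_v(s).$$
A superscript $\vee$ refers to the contragredients. We fix $\tau\in E^\times$ with $\bar\tau=-\tau$. Throughout, $S$ is a finite set containing the archimedean places, outside of which $2\tau^2$ is a unit and $\psi,\sigma,\pi$ are unramified.

We make three assumptions.

**(A)** $\pi$ comes from a Hilbert newform with weights $\ell_v\ge2$ of equal parity, and has no supercuspidal component.

**(B)** For every totally real field $K\supseteq F$ with $[K:F]\le n$, the tensor product $\pi_K$ of the local base changes of $\pi$ is cuspidal automorphic.

**(C)** Above each real place of $F$ there is at least one place $w$ of $E$ such that $\sigma_w$ has a nonzero $\mathrm O(n)$-fixed vector.

Assumption (B) is a theorem in two cases. It holds for every $n$ if $\pi$ is the base change of a classical newform, because every newform of weight at least 2 lifts to every totally real field (Dieulefait [Di], Theorem 1.2). It holds for every $\pi$ as in (A) if $n\le4$, by solvable base change and descent ([BGHT], Lemma 1.4). In both cases, local-global compatibility for Hilbert modular forms identifies all local components.

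**Theorem 1.** *Assume (A), (B) and (C).*

*(i) $\Lambda(s)$ is meromorphic on $\mathbb C$, and $\Lambda(s)=\epsilon(s)\Lambda^\vee(1-s)$.*

*(ii) $L_\infty(s)L^S(s)$ has only finitely many poles.*

*(iii) If $\sigma$ is spherical at all real places and all $\ell_v\ge4$, then $L_\infty(s)L^S(s)$ is entire. If moreover $\sigma$ is tempered above the finite places of $S$, then $\Lambda(s)$ is entire.*

For example, the theorem applies unconditionally, for every $n$, to a Maass cusp form of any level on $\mathrm{GL}_n$ over a real quadratic field, twisted by any newform of squarefree level and weight at least 2. We do not prove the Asai transfer itself. Nor do we treat imaginary $E$, or remove (A) and (C).

The proof starts from a second moment of Flicker's integral, twisted by two characters. We replace these characters by the local inducing characters of $\pi$, which are not automorphic. A descent in $n$ steps then turns the moment into a sum of values of the cusp forms $\pi_K$. An interlacing argument ensures that only totally real $K$ occur.

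Several ideas come from earlier work.

- Substituting Satake parameters into formulas for Eisenstein series is due to Ikeda [Ik].
- Fields of degree $n$ arise from mirabolic Eisenstein series in Jacquet–Zagier [JZ].
- Our orbital integrals are those of Jacquet–Rallis [JR], which also occur in Wang's trace formula for Asai L-values [Wn].
- Descent by partial Fourier transforms is used in [Ja], [Zh1] and [Be2]. Zhang [Zh2] views these orbital integrals as Whittaker functions on $\mathrm{SL}_2$.
- For $n=2$, Herman [He] continued the untwisted Asai L-function by means of the Kuznetsov formula. Sakellaridis [Sa] compares trace formulas by Poisson summation.

An approach to general triple products, conditional on a Poisson summation conjecture, is given in [GGHL].

## 2 The functional equation

We will deduce Theorem 1 from a statement about the partial L-function.

**Theorem 2.** *Assume (A), (B) and (C). Then $L^S(s)\prod_{v\mid\infty}\gamma_v(s)^{-1}$ is entire, and*
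$$L^S(s)=\prod_{v\in S}\gamma_v(s)\cdot L^{S,\vee}(1-s).$$

Part (i) of Theorem 1 is immediate. Moreover, every pole of $L_\infty L^S$ is a pole of $L^\vee_\infty(1-s)$. The latter lie in finitely many sets $s_0+\mathbb Z_{\geq0}$, while $L_\infty L^S$ is holomorphic far to the right. This gives (ii).

For (iii), we use the bounds of Jacquet–Shalika [JS] and the temperedness of $\pi$ [Bl]. The archimedean exponents of $\sigma$ lie in $(-\frac12,\frac12)$. So the poles of $L_\infty^\vee(1-s)$ have real part greater than $\min_v(\ell_v-1)/2\ge3/2$, where $L_\infty(s)$ is holomorphic.

The product $L^S$ converges absolutely in that region. Indeed, the Frobenius eigenvalues of $\rho_v$ have absolute value less than $Nv$, which controls the terms of degree at least 2 in $\log L^S$. Let $a_w$ be the Satake traces of $\sigma$. The trace of $\rho_v$ is bounded by $|a_w|^2+|a_{w'}|^2$ at split $v$, and by $Nv^{1/2}+|a_w|^2Nv^{-1/2}$ at inert $v$. Since $\sum|a_w|^2Nw^{-1-\varepsilon}<\infty$, the linear terms converge too. Thus $L_\infty L^S$ is entire. Under the temperedness assumption, $\Lambda$ and $\Lambda^\vee$ are holomorphic for $\operatorname{Re}s>0$, hence everywhere by (i).

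### 2.1 The global integral

For each $v$, choose characters $\alpha_v,\beta_v$ such that $\pi_v$ is the generic constituent of $\operatorname{Ind}(\alpha_v,\beta_v)$. There are three cases:

- $v$ is finite and both characters are unitary;
- $\pi_v$ is a twisted Steinberg representation and $\alpha_v/\beta_v=|\cdot|$;
- $v$ is real and $(\alpha_v/\beta_v)(x)=x^{\ell_v-1}\operatorname{sgn}x$.

In each case $\gamma_v(s)=\gamma(s,\rho_v\otimes\alpha_v,\psi_v)\gamma(s,\rho_v\otimes\beta_v,\psi_v)$. The characters $\alpha=\prod\alpha_v$ and $\beta=\prod\beta_v$ of $\mathbb A^\times$ have polynomial growth. They need not be trivial on $F^\times$, but their product $\omega_\pi$ is.

Let $G_k=\operatorname{Res}_{E/F}\mathrm{GL}_k$ and $H_k=\mathrm{GL}_k$. We omit the index when $k=n$. Write $\iota g={}^tg^{-1}$ and $|g|=|\det g|_E^{1/2}$. Let $X_k$ be the space of triples $(g,p,q)$, where $g\in G_k$, and $p$ is a column and $q$ a row of length $k$ over $F$. A pair $h=(h_1,h_2)\in H_k^2$ acts on the right by
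$$(g,p,q)h=(h_1^{-1}gh_2,\;h_2^{-1}p,\;qh_1).$$
Put $\chi(h)=\alpha(\det h_1)\beta(\det h_2)^{-1}$. Let $e$ be the last standard column vector. For a Schwartz function $\Phi$ on $X$, put $\Phi^h(g)=\Phi((g,e,{}^te)h)$.

Let $N,N^-\subset G$ be the upper and lower unipotent subgroups, and $N_H,N_H^-$ their intersections with $H$. Put $\psi_E(x+\tau y)=\psi(y)$. For $u$ in $N$ or $N^-$, let $\psi(u)$ be $\psi_E$ of the sum of the entries next to the diagonal.

A *Kloosterman distribution* is a tempered distribution $J$ on $G(F_v)$ or $G(\mathbb A)$ such that
$$J\bigl(f(u\,\cdot\,u^-)\bigr)=\psi(u)^{-1}\psi(u^-)^{-1}J(f).$$
For such a $J$ we put
$$Z(J,\Phi)=\int_{N_H\backslash H\times N_H^-\backslash H}J(\Phi^h)\chi(h)\,dh$$
whenever the integral converges absolutely. Measures are fixed in Section 3.3.

Examples are the orbital integrals $J_\gamma(f)=\int f(u\gamma u^-)\psi(u)\psi(u^-)\,du\,du^-$, taken modulo the stabilizer of $\gamma$ (globally, modulo its rational points). On the big cell, any local $J$ has the form $J(f)=j(d\mapsto J_d(f))$, for a distribution $j$ on the diagonal torus $(E_v^\times)^n$.

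For factorizable $\Phi\in\mathcal S(X(\mathbb A))$, define
$$Z(\Phi)=\sum_{\gamma\in N(F)\backslash G(F)/N^-(F)}Z(J_\gamma,\Phi).$$
Embed $\mathbb R_{>0}$ diagonally in the archimedean center of $G$, and put $\Phi_t(g,p,q)=\Phi(tg,p,q)$.

**Lemma 2.1.1.** *The expression $\sum_\gamma\int|J_\gamma(\Phi_t^h)\chi(h)|\,dh$ is finite. It is integrable against $|t|^a\,d^\times t$ for all large $a$.*

*Proof.* Use Iwasawa coordinates $h_1=a_1k_1$ and $\iota h_2=a_2k_2$. For a rapidly decreasing function $f$, the kernel $\sum_{\gamma\in G(F)}|f(x^{-1}\gamma y)|$ is $O(\|x\|^{N_0})$, with $N_0$ independent of $f$. Apply this to $|g|^a$ times any derivative of $\Phi$ in $g$, with or without the integration in $t$.

Now integrate by parts along the simple root groups at the real places, and use invariance under a compact open subgroup at the finite places. The integrand is then bounded by
$$(\|a_1\|\,\|a_2\|)^{N_1}\,|a_1a_2|^a$$
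times an adelic Schwartz function of the simple roots and last entries of $a_1$ and $a_2$. Here $N_1$ is independent of $a$. This is integrable for large $a$. ∎

### 2.2 The reciprocity formula

Let $Z^*$ be defined like $Z$, with $(\alpha,\beta)$ replaced by $(|\cdot|\alpha^{-1},|\cdot|\beta^{-1})$. Put
$$\Phi^*(g,p,q)=\int\Phi(\iota g,p',q')\,\psi(-{}^tp\,p'-q'\,{}^tq)\,dp'\,dq'.$$
At a real place $v$, write $E_v=\mathbb R\times\mathbb R$, with the place given by (C) first.

**Proposition 2.2.1.** (Reciprocity) *For each $v\in S$, let $\theta_v\in C_c^\infty((E_v^\times)^n)$. If $v$ is real, assume that all $n$ first components are positive on the support of $\theta_v$. Then there are $\Phi_v\in\mathcal S(X(F_v))$, $v\in S$, with the following properties.*

*(i) For any local Kloosterman distribution $J$, we have $Z(J,\Phi_v)=j(\theta_v)$ if $v$ is finite, and $Z^*(J,\Phi_v^*)=j(\theta_v)$ if $v$ is real, whenever the integral converges absolutely.*

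*(ii) If $\Phi$ is any factorizable function with these components in $S$, then $Z(\Phi_t)=Z^*((\Phi_t)^*)$ for all $t>0$.*

This is the main step, and Section 3 is devoted to it.

### 2.3 Nonvanishing of Bessel distributions

Let $\Sigma$ be an irreducible generic representation of $\mathrm{GL}_n$ over a local field. Its Bessel distribution is the Kloosterman distribution $J(f)=\lambda(\Sigma(f)\lambda')$. Here $\lambda$ is a nonzero Whittaker functional for $N$, and $\lambda'$ is a nonzero Whittaker distribution vector for $N^-$.

The restriction of $J$ to the big cell is nonzero. For real groups this is due to Shalika; see [AG], Corollary B. For $p$-adic groups see [AGK]. We need a refinement.

**Lemma 2.3.1.** *Suppose that $\Sigma$ is a spherical generic representation of $\mathrm{GL}_n(\mathbb R)$. Then $J$ is nonzero on $NT^+N^-$, where $T^+$ is the identity component of the diagonal torus $T$.*

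*Proof.* Let $V^+$ be the span of the vectors $\Sigma(f)\lambda'$ with $f\in C_c^\infty(NT^+N^-)$. It is stable under $T^+$. Suppose that $\lambda$ kills $V^+$.

Put $a_y=\operatorname{diag}(y^{n-1},\dots,y,1)$. By [Wa], §15.2, there is an asymptotic expansion
$$\lambda(\Sigma(a_y)\xi)\sim\sum_\mu y^\mu P_\mu(\log y,\xi)\qquad(y\to0^+),$$
where the $P_\mu$ are polynomials with coefficients continuous in $\xi$.

Not all $P_\mu$ vanish. To see this, take finitely many generators $\xi_i$ of the Harish-Chandra module over $U(\mathfrak n)$. The vector $f(y)=(\lambda(\Sigma(a_y)\xi_i))_i$ is a nonzero solution of a system $yf'=A(y)f$ with $A$ polynomial. By Gronwall's inequality it is not $O(y^M)$ for every $M$.

Choose $P_\mu\ne0$ with $\operatorname{Re}\mu$ minimal. For $U\in\mathfrak n$ we have $\lambda(\Sigma(a_y)U\xi)=y\,d\psi(U)\lambda(\Sigma(a_y)\xi)$, so $P_\mu(\cdot,U\xi)=0$. Hence the finite-dimensional space of continuous $N$-invariant functionals that kill $V^+$ is nonzero. It contains a $T^+$-eigenvector $\ell$.

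The diagonal sign matrices act trivially on all continuous $N$-invariant functionals. Otherwise some nonzero $T$-eigenfunctional would vanish on the spherical vector, and so on all its translates by the Iwasawa decomposition.

Therefore $f\mapsto\ell(\Sigma(f)\lambda')$ is a nonzero distribution which is equivariant for $NT$ on the left and $(N^-,\psi)$ on the right, and which vanishes on the whole big cell. This is impossible, because a Whittaker functional on a principal series is determined by its restriction to the open cell [CHM]. ∎

### 2.4 Isolation of a cusp form

After an imaginary shift of $s$, we may assume that $\sigma$ is trivial on $\mathbb R_{>0}$. Let $J_v$ and $J_v^*$ be Bessel distributions of $\sigma_v$ and $\sigma_v^\vee$. For $\Phi_v$ as in Proposition 2.2.1, put
$$I_v(s)=Z(J_v|\cdot|^s,\Phi_v),\qquad I_v^*(s)=Z^*(J_v^*|\cdot|^{-s},\Phi_v^*).$$

**Proposition 2.4.1.** *For a suitable normalization of the $J_v^*$, the functions*
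$$L^S(s)\prod_{v\in S}I_v(s)\quad(\operatorname{Re}s\gg0),\qquad L^{S,\vee}(1-s)\prod_{v\in S}I_v^*(s)\quad(\operatorname{Re}s\ll0)$$
*are restrictions of one entire function. The functions $I_v$ and $I_v^*$ are meromorphic, and $I_v^*=c_v\gamma_vI_v$, where the $c_v(s)$ are exponential functions with $\prod_{v\in S}c_v=1$.*

*Proof.* **Step 1: the spectral expression.** Put $M(s,\Phi)=\int_0^\infty Z(\Phi_t)|t|^s\,d^\times t$. We have $(\Phi_t)^*=(\Phi^*)_{1/t}$. So Proposition 2.2.1(ii), with Lemma 2.1.1 applied to both sides, shows that $M(s,\Phi)$ is entire and bounded in vertical strips.

We write the spectral formulas for $\Phi=f(g)\phi_2({}^tp)\phi_1(q)$. They extend to general $\Phi$ by continuity. For a Whittaker function $W$ on $G$, let
$$\Psi(s,W,\phi,\alpha)=\int_{N_H\backslash H}W(h)\phi({}^te\,h)\alpha(\det h)|h|^s\,dh$$
be Flicker's integral. Let $R$ be the regular representation on $L^2(\mathbb R_{>0}G(F)\backslash G(\mathbb A))$. For smooth vectors $\varphi$ of a fixed level, put
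$$\lambda_1(\varphi)=\Psi(s,W_\varphi,\phi_1,\alpha),\qquad\lambda_2(\varphi)=\Psi(s,W_{\varphi\circ\iota},\phi_2,\beta).$$

Smooth vectors have uniform moderate growth, by Sobolev's lemma. So the estimate in Lemma 2.1.1 shows that, for $\operatorname{Re}s$ large, $\lambda_1$ and $\lambda_2$ are bounded by a Sobolev norm, uniformly in vertical strips.

By its definition, $M(s,\Phi)$ is $\lambda_1\otimes\lambda_2$ applied to the kernel of the smoothing operator $R(f|\cdot|^s)$. That is,
$$M(s,\Phi)=\lambda_1\bigl(R(f|\cdot|^s)\lambda_2\bigr).\tag{2.1}$$
For $\operatorname{Re}s\ll0$, the expression through $Z^*$ gives the same formula, with $\lambda_1,\lambda_2$ replaced by
$$\lambda_1^*(\varphi)=\Psi(1-s,W_{\varphi\circ\iota},\hat\phi_1,\alpha^{-1}),\qquad\lambda_2^*(\varphi)=\Psi(1-s,W_\varphi,\hat\phi_2,\beta^{-1}).$$
The Fourier transforms here are taken with respect to $\psi^{-1}$.

**Step 2: projection to $\sigma$.** Let $T$ lie in the spherical Hecke algebra of $G$ outside $S$. Write $T=\sum_rT_r$, with $T_r$ supported on $|g|=r$. Let $\Phi_{(r)}$ have the given components in $S$. Outside $S$, let it be $T_r(g)$ times the characteristic function of the integral pairs $(p,q)$.

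The function $M_T(s)=\sum_rr^{-s}M(s,\Phi_{(r)})$ is entire and bounded in strips. Far to the right and far to the left, it is given by (2.1) and its analogue, with the operator $R(T)R(f_S|\cdot|^s)$. On the lines $\operatorname{Re}s=\pm A$, for $A$ large, we therefore have
$$|M_T(s)|\le C\|R(T)\|,$$
with $C$ independent of $T$ and $s$. By Phragmén–Lindelöf the same bound holds between these lines.

The joint eigenspace of the $R(T)$ with the eigenvalues of $\sigma$ consists of the vectors of $\sigma$ that are spherical outside $S$. This follows from Langlands' spectral decomposition, the classification theorem of [JS], and multiplicity one. By the spectral theorem, the projection onto this eigenspace is the strong limit of a bounded sequence $R(T_i)$.

By Vitali's theorem, the $M_{T_i}$ converge to a holomorphic function on the strip. Hence the $\sigma$-parts of the two spectral expressions continue each other. By uniqueness of Whittaker models and the unramified computation of [Fl], these parts are a common nonzero constant times the two products in the statement. Here $I_v$ is the product of the two local Flicker integrals, evaluated on $\sigma_v(f_v|\cdot|^s)\in\sigma_v\hat\otimes\sigma_v^\vee$. Likewise $I_v^*$ is the product of the two dual integrals, evaluated on the same vector.

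**Step 3: the local constants.** We have $W_{\varphi\circ\iota}(g)=W_\varphi(w_0\,\iota g)$ for a signed antidiagonal matrix $w_0\in H(F)$.

By Theorem 1 of [Be1], and its split case recalled there, the local integrals are meromorphic and satisfy a functional equation. Its factor is the Artin $\gamma$-factor times
$$\omega_{\sigma_v}(\tau')^{n-1}\,|\tau'|_{E_v}^{\frac{n(n-1)}2(s-\frac12)}\,\lambda_{E_v/F_v}(\psi_v)^{-\frac{n(n-1)}2},\qquad\tau'=\pm(2\tau)^{-1}.$$
Apply this to the twist of $\sigma_v$ by an extension of $\alpha_v$ to $E_v^\times$. We obtain
$$\Psi(1-s,W(w_0\,\iota\,\cdot),\hat\phi,\alpha_v^{-1})=\alpha_v(c)\,\kappa_v(s)\,\gamma(s,\rho_v\otimes\alpha_v,\psi_v)\,\Psi(s,W,\phi,\alpha_v).$$
Here $c=\pm\tau'^{\,n(n-1)}\in F^\times$, the exponential $\kappa_v$ does not depend on $\alpha_v$, and $\prod_{v\in S}\kappa_v=1$.

The same equation holds for $\beta_v$, with the same $c$. So $c_v=\omega_{\pi,v}(c)\kappa_v^2$, and the product of these over $S$ is 1. ∎

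### 2.5 Proof of Theorem 2

Fix $s_0\in\mathbb C$. By Proposition 2.2.1(i), we have $I_v(s)=j_v(\theta_v|\cdot|^s)$ for finite $v\in S$, and $I_v^*(s)=j_v^*(\theta_v|\cdot|^{-s})$ for real $v$. These functions are entire. By Section 2.3 and (C), we can choose the $\theta_v$ so that none of them vanishes at $s_0$.

By Proposition 2.4.1, the function
$$L^S(s)\prod_{v\in S,\ v\nmid\infty}I_v(s)\prod_{v\mid\infty}\frac{I_v^*(s)}{c_v(s)\gamma_v(s)}$$
is entire. So $L^S$ is meromorphic, and $L^S\prod_{v\mid\infty}\gamma_v^{-1}$ is holomorphic at the arbitrary point $s_0$. The same proposition gives
$$L^S(s)\prod_{v\in S}I_v(s)=L^{S,\vee}(1-s)\prod_{v\in S}\gamma_v(s)I_v(s).$$
Cancelling the nonzero function $\prod I_v$ completes the proof. ∎

## 3 Reciprocity

In this section we prove Proposition 2.2.1. We allow $(\alpha,\beta)$ to denote the original pair or its inverse, multiplied by a common integral power of $|\cdot|$. This replaces $\pi$ by a twist of $\pi$ or $\pi^\vee$, for which (B) still holds. Throughout, $0\le k\le n$.

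### 3.1 Orbital integrals

Let $Y_k$ be the same variety as $X_k$, with the action
$$(g,b,c)h=(h_1^{-1}gh_2,\;h_1^{-1}b,\;ch_2).$$
For $g\in G_k$, put $m=g\bar g^{-1}$ and $m'=\bar g^{-1}g$. Define
$$\begin{aligned}\text{on }X_k:\quad&P=\det(p,m'p,\dots,m'^{\,k-1}p),&Q&=\det(q;qm;\dots;qm^{k-1}),\\ \text{on }Y_k:\quad&P=\det(b,mb,\dots,m^{k-1}b),&Q&=\det(c;cm';\dots;cm'^{\,k-1}).\end{aligned}$$
On both spaces, $h$ multiplies $Q/P$ by $\det h_1h_2$, and fixes $PQ\det g$.

We call a point *regular* if $PQ$ is invertible. Its stabilizer is then trivial. We have $\bar m=m^{-1}$, $\bar m'=m'^{-1}$ and $\det m=\det m'$, so $\bar Q/Q=\bar P/P$. Thus $\delta=Q/P$ lies in $F^\times$. Put
$$O(x,\Phi)=\int_{H_k^2}\Phi(xh)\chi(h)\,dh,\qquad\Theta(\Phi)=\sum_x\alpha(\delta(x))\,O(x,\Phi),$$
where the sum is over the regular rational orbits. Each term is independent of the representative, because $\alpha\beta$ is trivial on $F^\times$.

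**Lemma 3.1.1.** *$\Theta(\Phi)$ converges absolutely for every Schwartz function $\Phi$.*

*Proof.* We use adelic norms on varieties, as in [Ko], §18. The regular set is affine and the action on it is free. So it is a Zariski locally trivial torsor over its quotient. Using finitely many local sections, each rational orbit has a representative $x$ such that
$$\|x\|\,\|h\|\ll\|xh\|_{\mathrm{reg}}^C\quad\text{for all }h.$$
The invariant $PQ\det g$ takes a value in $E^\times$ on the orbit. By the product formula, this value and its inverse have the same norm. Hence $\|xh\|_{\rm reg}\ll\|xh\|^{C'}$, where the last norm is taken on the whole space.

So $\Phi(xh)$ decreases faster than any power of $\|x\|\,\|h\|$, while $\alpha(\delta(x))\chi(h)$ grows polynomially. ∎

There are two ways to pass from a function on $Y_k$ to a function on $X_k$:
$$\mathcal F\Phi(g,p,q)=\int\Phi(g,b,c)\psi(qb+cp)\,db\,dc,\qquad\Phi^\circ(g,p,q)=\Phi(\iota g,{}^tq,{}^tp).$$
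If $\Phi$ carries the pair $(\alpha,\beta)$, we give $\mathcal F\Phi$ the pair $(\alpha|\cdot|,\beta|\cdot|)$, and $\Phi^\circ$ the pair $(\alpha^{-1},\beta^{-1})$. The first convention reflects the identity
$$\mathcal F(\Phi(\cdot\,h))=|h_1||h_2|^{-1}(\mathcal F\Phi)(\cdot\,h).\tag{3.1}$$
The substitution defining $\Phi^\circ$ changes $h$ to $\iota h$, and $(P,Q)$ to $(\bar Q,\bar P)$. Therefore
$$\Theta(\Phi^\circ)=\Theta(\Phi).\tag{3.2}$$
For $\Phi$ on $X$, we have $\Phi^*=(\mathcal F^{-1}\Phi)^\circ$. This function carries the pair used in $Z^*$.

### 3.2 Whittaker functions on GL(2)

Work over $F$ or $F_v$. Call $g$ *separable* if $m$ has distinct eigenvalues. The centralizer of $m$ in $M_k(E)$ is then stable under conjugation. So it equals $K\otimes E$, for an étale algebra $K\subset M_k(F)$ of degree $k$.

For $a\in K$ we have $g^{-1}ag=\bar g^{-1}a\bar g\in M_k(F)$. Any two embeddings of $K$ in $M_k(F)$ are conjugate. So after translating $g$ on the right by $H_k$, we may assume that $g\in(K\otimes E)^\times$. Then $m=m'$, and the stabilizer of $g$ in $H_k^2$ is the diagonal $K^\times$.

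Identify columns with $K$, and rows with $K$ by the trace form. On both $X_k$ and $Y_k$, an element $t\in K^\times$ acts on the fiber over $g$ by $(p,q)\mapsto(t^{-1}p,tq)$. Moreover
$$\delta(g,p,q)=\delta_g\,N_{K/F}(q/p),\tag{3.3}$$
with the same constant $\delta_g$ on the two spaces.

Choose a smooth function $\varrho$ on $H_k^2$, with support proper over $K^\times\backslash H_k^2$, such that $\int_{K^\times}\varrho(th)\,d^\times t=1$. At real places we take it tempered, using finitely many semialgebraic local sections. The orbit of $g$ is closed, so
$$\phi(p,q)=\int\varrho(h)\Phi((g,p,q)h)\chi(h)\,dh$$
is a Schwartz function on $K^2$. In the global setting it can be taken factorizable, and equal to the characteristic function of the integral points at almost all places. By (3.1), the function attached to $\mathcal F\Phi$ is
$$\hat\phi(p,q)=\int\phi(b,c)\,\psi(\operatorname{tr}(qb+cp))\,db\,dc.$$

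Write $\alpha_K=\alpha\circ N_{K/F}$ and $\beta_K=\beta\circ N_{K/F}$. For $u\in K^\times$, put
$$W_\phi(u)=\int_{K^\times}\phi(t^{-1},tu)\,\beta_K(t^{-1})\alpha_K(tu)\,d^\times t=\alpha_K(u)\,O((g,1,u),\Phi).\tag{3.4}$$

We recall some local facts from [JL], §§1, 3 and 5.

- The function $|u|^{1/2}W_\phi(u)$ is the value at $\operatorname{diag}(u,1)$ of the Whittaker function attached to $\phi$ by the Weil representation.
- These Whittaker functions form the Whittaker model $\mathcal W$ of $\operatorname{Ind}(\alpha_K,\beta_K)$, with the characters ordered so that the generic constituent is a subrepresentation.
- Replacing $\phi$ by $\hat\phi$ is right translation by $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, for self-dual measures.

The Mellin transform of $W_\phi$ is a Tate integral in each variable. So, in the sense of analytic continuation,
$$\int W_{\hat\phi}\,|\cdot|(\alpha_K\beta_K\nu)^{-1}\,d^\times u=\gamma(\alpha_K\nu)\gamma(\beta_K\nu)\int W_\phi\,\nu\,d^\times u.\tag{3.5}$$
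In particular $W_\phi=0$ if and only if $W_{\hat\phi}=0$. It follows that an element of $\mathcal W$ is determined by its restriction to the torus. Finally, multiplying both $\alpha$ and $\beta$ by $|\cdot|$ only multiplies $W_\phi(u)$ by $|u|$.

### 3.3 Descent

Let $u(B)$ and $u^-(C)$ be the upper and lower block unipotent matrices of type $(k-1,1)$. For $y=(g',b,c)\in Y_{k-1}$, $d\in E^\times$ and $\xi,\eta\in F^{k-1}$, put
$$[y,d;\xi,\eta]=\bigl(u(\xi+\tau b)\operatorname{diag}(g',d)\,u^-(\eta+\tau c),\ e,\ {}^te\bigr)\in X_k.$$
Write $[y,d]=[y,d;0,0]$. The function $qgp$ is an invariant on $X_k$, and it takes the value $d$ at these points.

The group $H_k^2$ is transitive on pairs of nonzero vectors $(p,q)$. The stabilizer of $(e,{}^te)$ acts by translations on $(\xi,\eta)$, and through $H_{k-1}^2$ on $y$. So $y\mapsto[y,d]$ is a bijection from the orbits in $Y_{k-1}$ to the orbits in $X_k$ with $qgp=d$.

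**Lemma 3.3.1.** *We have $P([y,d])=\kappa P(y)$ and $Q([y,d])=\kappa Q(y)$, where $\kappa=(-2\tau d)^{k-1}\det\bar g'^{-1}$. In particular, the bijection preserves regularity and $\delta$.*

*Proof.* Put $D=\operatorname{diag}(g',d)$, and let $m_0,m_0'$ be the matrices attached to $g'$. Then
$$m=u(\tau b)\,D\,u^-(2\tau c)\,\bar D^{-1}u(\tau b).$$
Its lower left block is $r=2\tau d\,c\,\bar g'^{-1}$, and its upper left block is $m_0+\tau br$. Row reduction gives
$$Q([y,d])=(-1)^{k-1}\det(r;rm_0;\dots;rm_0^{k-2}).$$
Now use $\bar g'^{-1}m_0=m_0'\bar g'^{-1}$.

Similarly, $m'=u^-(\tau c)\bar D^{-1}u(2\tau b)Du^-(\tau c)$ has upper right block $r'=2\tau d\,\bar g'^{-1}b$ and upper left block $m_0'+\tau r'c$. Column reduction gives the formula for $P$. ∎

Now work over $F_v$. Let $C_k$ be the standard maximal compact subgroup of $H_k(F_v)$, with volume 1. Let $A$ be the central subgroup $\varpi^{\mathbb Z}$ or $\mathbb R_{>0}$. Additive measures on $F_v$ are self-dual, and we give $E_v=F_v+\tau F_v$ the product measure. We normalize Haar measures inductively by
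$$h_1=u(\xi)\operatorname{diag}(h_1',1)z_1,\qquad dh_1=|h_1'|^{-1}\,d\xi\,dh_1'\,dz_1\qquad(z_1\in AC_k).$$
Applying $\iota$, we get $dh_2=|h_2'|\,d\eta\,dh_2'\,dz_2$ for $h_2=u^-(\eta)\operatorname{diag}(h_2',1)z_2$.

For $\Phi\in\mathcal S(X_k(F_v))$, define a function on $Y_{k-1}$, carrying the same pair $(\alpha,\beta)$, by
$$D_d\Phi(y)=\int_{(AC_k)^2}\iint\Phi([y,d;\xi,\eta]z)\chi(z)\,d\xi\,d\eta\,dz.$$
This is a Schwartz function. Indeed, the set $qgp=d$ is closed in $X_k$, and $(y,\xi,\eta,z)$ parametrizes it up to the action of $C_{k-1}^2$.

Suppose that $v\notin S$ and that $d$ is a unit. Then $D_d$ takes the characteristic function of the integral points of $X_k$ to that of $Y_{k-1}$. For in this case $qgp=d$ forces $p$ and $q$ to be primitive, and the block decomposition of $g$ is then integral.

Substitute the coordinates above into the orbital integral. The changes of variable $\xi\mapsto h_1'\xi$ and $\eta\mapsto\eta h_2'^{-1}$ cancel the two moduli. Whenever the integrals converge absolutely, we get
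$$O([y,d],\Phi)=O(y,D_d\Phi).\tag{3.6}$$

For $d=(d_1,\dots,d_n)$, define the number
$$\mathcal K(d,\Phi)=\mathcal FD_{d_1}\cdots\mathcal FD_{d_n}\Phi.$$
Call $\Phi$ *cellular* if $qgp$ stays in one compact subset of $E_v^\times$ on the supports of all the functions $\mathcal FD_{d_{k+1}}\cdots\mathcal FD_{d_n}\Phi$, for $1\le k\le n$. In that case $\mathcal K(\cdot,\Phi)\in C_c^\infty((E_v^\times)^n)$.

**Lemma 3.3.2.** *Whenever the integrals on the left converge absolutely:*

*(i) $Z(J_d,\Phi)=\mathcal K(d,\Phi)$ for every $\Phi$.*

*(ii) $Z(J,\Phi)=j(\mathcal K(\cdot,\Phi))$ for every Kloosterman distribution $J$, if $\Phi$ is cellular.*

*Proof.* On the open set where the last diagonal entry is invertible, $J$ has the form
$$J(f)=J'\Bigl(\iint f\bigl(u(B)\operatorname{diag}(g',d_n)u^-(C)\bigr)\,\psi_E(B_{n-1}+C_{n-1})\,dB\,dC\Bigr).$$
Here $J'$ is a distribution in $(g',d_n)$ which is a Kloosterman distribution in $g'$. In both cases of the lemma, this formula applies to $f=\Phi^h$.

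Write $h_i=\operatorname{diag}(h_i',1)z_i$. The quotient measure is $|h_1'|^{-1}|h_2'|\,dh'\,dz$. Substitute $B=h_1'(\xi+\tau b)$ and $C=(\eta+\tau c)h_2'^{-1}$. The Jacobian is $|h_1'|^2|h_2'|^{-2}$, and the character becomes $\psi({}^te\,h_1'b+c\,h_2'^{-1}e)$.

Integrating in $z,\xi,\eta,b,c$, we obtain
$$Z(J,\Phi)=\int J'\bigl((\mathcal FD_{d_n}\Phi)^{h'}\bigr)\,\chi(h')|h_1'||h_2'|^{-1}\,dh'.$$
This is an absolutely convergent integral of the same type in rank $n-1$, with $d_n$ as a parameter. Now iterate. ∎

**Lemma 3.3.3.** *Every $\theta\in C_c^\infty((E_v^\times)^n)$ equals $\mathcal K(\cdot,\Phi)$ for some cellular $\Phi$.*

*Proof.* Suppose given a family $\Phi'_d\in\mathcal S(Y_{k-1})$, smooth and compactly supported in $d$, which transforms under $C_{k-1}^2$ by $\chi^{-1}$. Choose a smooth compactly supported function $\varrho(\xi,\eta,z)$ of integral 1. Take it invariant under $C_{k-1}^2$ in $(\xi,\eta)$, and dependent on $z$ only through its $A^2$-component. Define
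$$\Phi([y,d;\xi,\eta]z)=\chi(z)^{-1}\varrho(\xi,\eta,z)\,\Phi'_d(y),$$
and put $\Phi=0$ elsewhere.

This is a well defined Schwartz function, with $D_d\Phi=\Phi'_d$. On its support, $qgp$ stays in a compact subset of $E_v^\times$. Both $\Phi$ and $\mathcal F^{-1}\Phi$ transform under $C_k^2$ by $\chi^{-1}$.

Start from $\theta$, and alternate this construction with $\mathcal F^{-1}$, treating the remaining $d_i$ as parameters. ∎

### 3.4 Admissible functions

We need the functions $W_\phi$ to belong to $\pi_K$ itself, and to vanish unless $K$ is totally real. Both properties must survive descent.

Over a field splitting $E$, write $g=(g_1,g_2)$, $d=(d',d'')$ and $\tau=(\tau_0,-\tau_0)$. Define invariant rational functions of $z$ by
$$\mu_x(z)=q\,(g_2^{-1}-zg_1^{-1})^{-1}p\quad\text{on }X_k,\qquad\mu_y(z)=z\,c\,(g_1-zg_2)^{-1}b\quad\text{on }Y_k.$$

**Lemma 3.4.1.** *For $y=(g',b,c)$ and $x=[y,d]$,*
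$$\mu_x(z)=\frac{\det(g_2'^{-1}-zg_1'^{-1})}{\det(g_2^{-1}-zg_1^{-1})},\qquad-\frac1{\mu_x(z)}=\frac z{d'}-\frac1{d''}+4\tau_0^2\,\mu_y(z).$$

*Proof.* Put $U_\pm=g_2'^{-1}\pm zg_1'^{-1}$. Then
$$g_2^{-1}-zg_1^{-1}=\begin{pmatrix}U_-&\tau_0U_+b\\ \tau_0\,cU_+&\tau_0^2\,cU_-b+1/d''-z/d'\end{pmatrix}.$$
The first formula is Cramer's rule. For the second, note that $1/\mu_x$ is the Schur complement of $U_-$, and that
$$U_+U_-^{-1}U_+-U_-=4z\,(g_1'-zg_2')^{-1}.\qquad∎$$

Let $v$ be real. Call a regular point of $X_k$ or $Y_k$ *positive* if its function $\mu$ satisfies $\operatorname{Im}\mu\ge0$ on the upper half plane. For a real rational function, this means that it is a linear function of nonnegative slope plus a sum of terms $a/(z_0-z)$, with $a>0$ and $z_0$ real.

Positivity is a closed condition on the regular set. At a regular point both vectors are cyclic, so the reduced denominator of $\mu$ is the characteristic polynomial of $g_1g_2^{-1}$. Hence a positive point is separable, with $K=\mathbb R^k$. For diagonal separable $g$, computing the residues shows that, on either space,
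$$(g,p,q)\text{ is positive}\iff g_{1,i}\,p_iq_i>0\ \text{ for all }i.\tag{3.7}$$
The map $\mu\mapsto-1/\mu$ preserves the upper half plane, and $\mu_y$ is bounded at infinity. So Lemma 3.4.1 gives the interlacing property
$$[y,d]\text{ is positive}\iff d'>0\text{ and }y\text{ is positive}.\tag{3.8}$$

We now define when a Schwartz function $\Phi$ on $X_k(F_v)$ or $Y_k(F_v)$ is *admissible*.

- If $v$ is finite and $\pi_v$ is a principal series, every $\Phi$ is admissible.
- If $v$ is real, we require $O(x,\Phi)=0$ at every regular point $x$ which is not positive.
- If $v$ is finite and $\alpha_v/\beta_v=|\cdot|$, we require $O(x,\Phi)=0$ whenever $g$ is separable, $Q(x)\ne0$ and $P(x)=0$. If $\alpha_v/\beta_v=|\cdot|^{-1}$, we exchange $P$ and $Q$.

We treat only the first of the two Steinberg cases, since the other is symmetric. In that case
$$O((g,p,1),\Phi)=\int_{K^\times}\phi(t^{-1}p,t)\,|t|_K\,d^\times t.\tag{3.9}$$
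This converges absolutely for all $p\in K$, and is continuous in $p$.

**Lemma 3.4.2.** *The operations $\mathcal F^{\pm1}$, $\circ$ and its inverse preserve admissibility. If $\Phi$ is admissible and $g$ is separable, the Whittaker function attached to $\phi$ lies in the Whittaker model of the base change of $\pi_v$ to $K$.*

*Proof.* The assertion for $\circ$ follows from (3.7), and from the exchange of $P$ and $Q$. For a principal series, $\mathcal W$ is irreducible and there is nothing more to prove.

Suppose that $\pi_v$ is Steinberg, and write $K=\prod K_i$ as a product of fields. For one field, the Steinberg subspace of $\mathcal W$ is cut out by the vanishing of $\beta_K^{-1}W_\phi$ at $u=0$. In general, $\beta_K^{-1}W_\phi$ is the function (3.9). So admissibility says exactly that the Whittaker function lies in the tensor product of the Steinberg subspaces. This condition is stable under $w$.

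Let $v$ be real. If $K\neq\mathbb R^k$, then $W_\phi=0$, and so $W_{\hat\phi}=0$. If $K=\mathbb R^k$, the condition is that $W_\phi$ be supported in the orthant given by (3.7). We may argue one variable at a time.

Let $\mathcal W^\pm\subset\mathcal W$ be the subspace where $W_\phi$ is supported on $\pm u>0$. This means that the Mellin transform is multiplied by $\pm1$ under $\nu\mapsto\nu\operatorname{sgn}$. The factor $\gamma(\alpha\nu)\gamma(\beta\nu)$ is unchanged by this substitution, since it is the $\gamma$-factor of a discrete series representation. By (3.5), $\mathcal W^\pm$ is stable under $w$, and hence under $\mathrm{SL}_2(\mathbb R)$. Every proper closed $\mathrm{SL}_2(\mathbb R)$-submodule of $\mathcal W$ lies in the discrete series. This proves the last assertion.

We have also shown that the orbital integrals of $\mathcal F^{\pm1}\Phi$ vanish at the separable regular points which are not positive. These are dense in the open set of all regular points which are not positive. Orbital integrals are continuous on the regular set, so $\mathcal F^{\pm1}\Phi$ is admissible. ∎

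**Lemma 3.4.3.** *Let $\Phi\in\mathcal S(X_k(F_v))$.*

*(i) If $\Phi$ is admissible, so is every $D_d\Phi$.*

*(ii) Suppose that $qgp$ is invertible on the support of $\Phi$, with positive first component if $v$ is real. If every $D_d\Phi$ is admissible, so is $\Phi$.*

*Proof.* For real $v$, both parts follow from (3.6) and (3.8). Let $\pi_v$ be Steinberg. By Lemma 3.3.1 and (3.6), the conditions at $y$ and at $[y,d]$ are equivalent when both points are separable. It remains to reach the other points by continuity.

(i) Let $y=(g',b,c)$ be separable, with $Q\neq0$ and $P=0$. The same is true of $y_t=(g',tb,c)$. At $t=0$, the matrix $m$ of $[y_t,d]$ is block triangular, with the eigenvalues of $m_0$ together with $d/\bar d$. So $[y_t,d]$ is separable for a dense set of pairs $(t,d)$, and there $O(y_t,D_d\Phi)=0$. This expression is continuous in $(t,d)$, by (3.9) and the local constancy of $D_d\Phi$ in $d$. Hence it vanishes identically.

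(ii) Consider a point $(g,p,1)$ with $g$ separable and $p_i=0$ in some factor $K_i$. If $K=K_i$, then $qgp=0$, and the orbit misses the support of $\Phi$.

Otherwise, let $p$ vary in the subspace $p_i=0$. The conditions that $qgp$ be invertible and that the descended point be separable are Zariski open. They hold over an algebraic closure when $p$ is an eigenvector of $m$. Indeed $\mu_x$ then has a single pole, so the first formula of Lemma 3.4.1 shows that $m_0$ has the other $k-1$ eigenvalues of $m$. Thus (3.9) vanishes on a dense subset of this subspace, and hence on all of it. ∎

### 3.5 The summation formula

Call a factorizable adelic function admissible if all its components are.

**Proposition 3.5.1.** *If $\Phi\in\mathcal S(Y_k(\mathbb A))$ is admissible, then $\Theta(\Phi)=\Theta(\mathcal F\Phi)$.*

*Proof.* Both $\Phi$ and $\mathcal F\Phi$ are admissible. So on either side, only orbits which are positive at every real place contribute. For these, $g$ is separable, and $K$ is a product of totally real fields of degree at most $n$ over $F$.

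Group the terms according to the double coset of $g$. The regular orbits over $g$ are represented by the points $(g,1,u)$ with $u\in K^\times$. By (3.3) and (3.4), the two contributions of $g$ are
$$\alpha(\delta_g)\sum_{u\in K^\times}W_\phi(u)\qquad\text{and}\qquad\alpha(\delta_g)\sum_{u\in K^\times}W_{\hat\phi}(u).$$
By Lemma 3.4.2 and (B), the Whittaker function attached to $\phi$ is that of a cusp form $\varphi\in\pi_K$ on $\mathrm{GL}_2(\mathbb A_K)$. The two sums are the Fourier expansions of $\varphi(1)$ and $\varphi(w)$. These are equal because $w\in\mathrm{GL}_2(K)$. ∎

**Proposition 3.5.2.** *If $\Phi\in\mathcal S(X(\mathbb A))$ is admissible, and cellular at some place, then $\Theta(\Phi)=Z(\Phi)$.*

*Proof.* Let $\Phi'$ be an admissible function on $X_k(\mathbb A)$. If a rational orbit contributes to $\Theta(\Phi')$, then $qgp\in E$ has positive first components by (3.7). In particular $qgp\neq0$. So Lemma 3.3.1, (3.6), Lemma 3.4.3(i) and Proposition 3.5.1 give
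$$\Theta(\Phi')=\sum_{d\in E^\times}\Theta(D_d\Phi')=\sum_{d\in E^\times}\Theta(\mathcal FD_d\Phi').$$
Each $\mathcal FD_d\Phi'$ is again admissible. After $n$ steps we obtain the iterated sum
$$\Theta(\Phi)=\sum_{d_n}\cdots\sum_{d_1}\prod_v\mathcal K(d,\Phi_v).$$

On the other hand, $Z(\Phi)$ is the absolutely convergent sum of the Euler products $Z(J_\gamma,\Phi)$. If $\gamma$ lies outside the big cell, the factor at the cellular place vanishes by Lemma 3.3.2(ii). The remaining double cosets are represented by the diagonal matrices $d\in(E^\times)^n$. By Lemma 3.3.2(i), their terms are $\prod_v\mathcal K(d,\Phi_v)$. ∎

### 3.6 Proof of the reciprocity formula

For finite $v\in S$, let $\Phi_v$ be the cellular function attached to $\theta_v$ by Lemma 3.3.3. For real $v$, let $\Phi_v^*$ be the cellular function attached to $\theta_v$ for the dual pair of characters; this determines $\Phi_v$. Part (i) of Proposition 2.2.1 is then Lemma 3.3.2(ii).

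Each step of the construction in Lemma 3.3.3 preserves admissibility, by Lemmas 3.4.2 and 3.4.3(ii). So does the operation $*$ and its inverse. Outside $S$, every function is admissible. Thus $\Phi$ and $\Phi^*$ are both admissible.

The function $\Phi^*$ is cellular at the real places. The function $\Phi$ is cellular at the finite places of $S$, which include those above 2. Scaling $g$ by $t>0$ preserves all these properties. Hence Proposition 3.5.2, Proposition 3.5.1 and (3.2) give
$$Z(\Phi_t)=\Theta(\Phi_t)=\Theta(\mathcal F^{-1}\Phi_t)=\Theta((\Phi_t)^*)=Z^*((\Phi_t)^*).$$
This proves Proposition 2.2.1, and with it Theorems 2 and 1. ∎

## References

[AG] A. Aizenbud, D. Gourevitch, *Vanishing of certain equivariant distributions on spherical spaces*, Math. Z. 279 (2015).

[AGK] A. Aizenbud, D. Gourevitch, A. Kemarsky, *Vanishing of certain equivariant distributions on p-adic spherical spaces, and nonvanishing of spherical Bessel functions*, IMRN (2015).

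[BGHT] T. Barnet-Lamb, D. Geraghty, M. Harris, R. Taylor, *A family of Calabi–Yau varieties and potential automorphy II*, Publ. RIMS 47 (2011).

[Be1] R. Beuzart-Plessis, *Archimedean theory and ε-factors for the Asai Rankin–Selberg integrals*, arXiv:1812.00053.

[Be2] R. Beuzart-Plessis, *A new proof of the Jacquet–Rallis fundamental lemma*, Duke Math. J. 170 (2021).

[Bl] D. Blasius, *Hilbert modular forms and the Ramanujan conjecture*, in Noncommutative Geometry and Number Theory, Vieweg, 2006.

[CHM] W. Casselman, H. Hecht, D. Miličić, *Bruhat filtrations and Whittaker vectors for real groups*, Proc. Sympos. Pure Math. 68 (2000).

[Di] L. Dieulefait, *Automorphy of Symm⁵(GL(2)) and base change*, J. Math. Pures Appl. 104 (2015).

[Fl] Y. Flicker, *Twisted tensors and Euler products*, Bull. Soc. Math. France 116 (1988).

[GGHL] J. Getz, M. Gu, C.-H. Hsu, S. Leslie, *On triple product L-functions and the fiber bundle method*, arXiv:2503.21648.

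[He] P. E. Herman, *Quadratic base change and the analytic continuation of the Asai L-function: a new trace formula approach*, arXiv:1008.3921.

[Ik] T. Ikeda, *On the lifting of elliptic cusp forms to Siegel cusp forms of degree 2n*, Ann. of Math. 154 (2001).

[Ja] H. Jacquet, *Smooth transfer of Kloosterman integrals*, Duke Math. J. 120 (2003).

[JL] H. Jacquet, R. Langlands, *Automorphic Forms on GL(2)*, Lecture Notes in Math. 114, 1970.

[JR] H. Jacquet, S. Rallis, *On the Gross–Prasad conjecture for unitary groups*, Clay Math. Proc. 13 (2011).

[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I, II*, Amer. J. Math. 103 (1981).

[JZ] H. Jacquet, D. Zagier, *Eisenstein series and the Selberg trace formula II*, Trans. AMS 300 (1987).

[Ko] R. Kottwitz, *Harmonic analysis on reductive p-adic groups and Lie algebras*, Clay Math. Proc. 4 (2005).

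[Sa] Y. Sakellaridis, *Beyond endoscopy for the relative trace formula II: global theory*, arXiv:1402.3524.

[Sh] F. Shahidi, *A proof of Langlands' conjecture on Plancherel measures; complementary series for p-adic groups*, Ann. of Math. 132 (1990).

[Sn] D. Shankman, *Local Langlands correspondence for Asai L functions and ε-factors*, arXiv preprint, 2018.

[Wa] N. Wallach, *Real Reductive Groups II*, Academic Press, 1992.

[Wn] D. Wang, *Twisted Gan–Gross–Prasad conjecture for unramified quadratic extensions*, arXiv:2307.15234.

[Zh1] W. Zhang, *Fourier transform and the global Gan–Gross–Prasad conjecture for unitary groups*, Ann. of Math. 180 (2014).

[Zh2] W. Zhang, *Weil representation and arithmetic fundamental lemma*, Ann. of Math. 193 (2021).
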